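\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BD}{\mathbb D}
\nc{\BP}{\mathbb P}\nc{\BR}{\mathbb R}\nc{\BZ}{\mathbb Z}
\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\CC}{\mathcal C}\nc{\cD}{\mathcal D}
\nc{\CE}{\mathcal E}\nc{\CG}{\mathcal G}\nc{\CI}{\mathcal I}\nc{\CK}{{\mathcal K}}
\nc{\CL}{\mathcal L}\nc{\CO}{{\mathcal O}}\nc{\CP}{\mathcal P}\nc{\CQ}{\mathcal Q}
\nc{\CR}{\mathcal R}
\nc{\bM}{{\mathbf M}}\nc{\bN}{{\mathbf N}}\nc{\fo}{\mathfrak o}
\nc{\bomega}{\boldsymbol{\omega}}
\nc{\Gr}{{\on{Gr}}}\nc{\LGr}{{\on{LGr}}}\nc{\Sat}{\on{Sat}}\nc{\Sp}{\on{Sp}}
\nc{\Res}{\on{Res}}\nc{\hyp}{\on{hyp}}\nc{\pr}{\on{pr}}\nc{\ev}{\on{ev}}
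\nc{\nil}{{\mathrm{nil}}}

\begin{document}

\title{Coulomb branches of nonlinear noncotangent type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group and $\bM$ a smooth affine Hamiltonian $G$-variety whose symplectic form has weight $2$ for a commuting action of $\BC^\times$. Under an anomaly cancellation condition we attach to $\bM$ a ring object of the derived Satake category of $G$, and hence a Coulomb branch and an $S$-dual. Neither a polarization nor a linear structure is needed. For symplectic representations we recover the ring object of Braverman, Dhillon, Finkelberg, Raskin and Travkin, and for cotangent bundles that of Braverman, Finkelberg and Nakajima. The object is defined by vanishing cycles and its product by fusion. We also prove a monopole formula, and show that the $S$-dual of the Whittaker cotangent bundle of $G$ is a point.
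\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ring objects, Coulomb branches and $S$-duals}
Let $G$ be a connected complex reductive group, $\CK=\BC(\!(t)\!)\supset\CO=\BC[\![t]\!]$, and $\Gr=G_\CK/G_\CO$. A Hamiltonian $G$-variety $\bM$ is expected to determine a ring object $\CA_{G,\bM}$ of the derived Satake category $D_{G_\CO}(\Gr)$. Such an object gives two algebras,
\begin{equation}\label{two}
H^\bullet_{G_\CO}(\Gr,\CA_{G,\bM})\qquad\text{and}\qquad
H^\bullet_{G_\CO}(\Gr,\CA_{G,\bM}\otimes^!\CA_{\rm reg}),
\end{equation}
where $\CA_{\rm reg}$ is the perverse sheaf corresponding to $\BC[G^\vee]$. Their spectra are the Coulomb branch and the $S$-dual $\bM^\vee$. The second algebra is the Plancherel algebra of relative Langlands duality~\cite{bzsv}.

The ring object has been constructed in two situations. The first is $\bM=T^*\bN$ for a smooth affine $G$-variety $\bN$~\cite{bfn1,bfn2}, with a variant for twisted cotangent bundles in~\cite[\S8]{bzsv}. This uses sheaves on the loop space of $\bN$, and so needs a polarization. The second is the case of a symplectic representation, which is the main result of~\cite{bdfrt}; see~\cite{t} for another approach to its Coulomb branch. This uses the Weyl algebra of $\bM_\CK$, and so needs a linear structure.

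In~\cite[\S1.7.1]{bdfrt} an $S$-duality is predicted for affine Hamiltonian varieties with a $\BC^\times$-action of weight $2$, subject to an anomaly cancellation condition which is left unformulated there. The problem of defining $\bM^\vee$ in this generality is also raised in~\cite[\S1]{n2}. We solve it for all smooth $\bM$.

\subsection{The main result}
Throughout, $\bM$ is a smooth affine $G$-variety with an invariant $1$-form $\theta$ such that $\omega=d\theta$ is symplectic. The moment map is $\langle\mu,\xi\rangle=\theta(\xi)$. If an invariant symplectic form has weight $2$ for a $\BC^\times$-action commuting with $G$, then half of its contraction with the Euler field is such a $\theta$.

In order to include anomalous examples we fix a symplectic representation $W$ of $G$, possibly zero. Let $\CL_W$ be its determinant line bundle on $\Gr$, and $\Sat_W$ the renormalized derived Satake category twisted by the gerbe of square roots of $\CL_W$. The role of the square root chosen in~\cite[\S4.1]{bdfrt} is played by an \emph{orientation} of $(\bM,W)$, defined in~\S\ref{functional}.

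\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\item[(a)] An orientation $\fo$ of $(\bM,W)$ determines a unital associative ring object $\CA_{G,\bM}\in\Sat_W$. It depends only on the $G$-variety $\bM$ and on $\omega,\mu,\fo$. The algebra $H^\bullet_{G_\CO}(\Gr,\CA_{G,\bM}\otimes^!\CB)$ is supercommutative for every commutative ring object $\CB$ in ind-perverse sheaves. If $W=0$, both algebras~\eqref{two} are supercommutative.
\item[(b)] An orientation exists if, for some equivariant line bundle $\CE$ on $\bM$,
\[c_2^G(T\bM)+c_2^G(W)=c_1^G(\CE)^2\quad\text{in }H^4_G(\bM,\BZ/2).\]
\item[(c)] If $\bM$ is a symplectic representation and $W=\bM$, there is a tautological orientation, and $\CA_{G,\bM}$ is isomorphic to the ring object of~\cite{bdfrt}.
\item[(d)] If $\bM=T^*\bN$ and $W=0$, the polarization determines an orientation, and $\CA_{G,\bM}$ is isomorphic to the ring object of~\cite{bfn2}, regraded as in~\cite[\S4.2]{bdfrt}.
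\item[(e)] If $\bM=G\times\Sigma$, where $\Sigma$ is the Kostant slice, and $W=0$, then $\bM^\vee$ is a point.
\end{enumerate}
\end{thm}

For a hyperspherical variety and $W=0$, the condition in (b) is the anomaly condition of~\cite[\S5]{bzsv}. So every anomaly-free hyperspherical variety, polarized or not, has a Plancherel algebra. Since the $S$-dual of a point is $G^\vee\times\Sigma^\vee$, part (e) is a case of the involutivity expected in~\cite[\S1.7.3]{bdfrt} and~\cite[\S3.4]{n2}. Odd elements do occur in general: for trivial $G$ both algebras~\eqref{two} are $H^\bullet(\bM)$.

\subsection{Idea of the construction}
For $g\in G_\CK$, the arc space $\bM_\CO$ and its translate $g\bM_\CO$ are Lagrangian in $\bM_\CK$. We show that their intersections form a relative critical locus $\CR$ over $\Gr$, with an explicit potential. A sheaf $F$ on $\Gr$ therefore has vanishing cycles on $\CR$. Their cohomology is a functional $\Psi(F)$, and $\CA_{G,\bM}$ is the object representing it.

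The difficulty is the product $\Psi(F_1)\otimes\Psi(F_2)\to\Psi(F_1\star F_2)$. We obtain it by letting two points of the affine line collide. Vanishing cycles do not commute with restriction to the diagonal, so a specialization map does not exist for formal reasons. The main step is Proposition~\ref{bc}. It says that the discrepancy vanishes after direct image to $\bM/\!\!/G$, at every point where the moment map is nilpotent. Near such a point the symplectic slice theorem provides a contracting $\BC^\times$-action. Combined with loop rotation it preserves the potential, and hyperbolic localization gives the vanishing.

\subsection{Earlier work, and what is not proved}
The use of vanishing cycles for Coulomb branches was proposed by Nakajima~\cite{n1}. The functor of~\S\ref{vc} is a special case of the perverse pullback of Khan, Kinjo, Park and Safronov~\cite{kkps1}, which extends~\cite{j,bbdjs}. We include a short construction because we need holomorphic charts and control of signs. In~\cite{kkps2} perverse pullbacks are used to define global period sheaves of Hamiltonian spaces, and $\Psi$ is a local analogue of these. The description of the product by specialization goes back, for cotangent type, to~\cite{bfn2}. Part (e) is a local counterpart of the description of the Whittaker functional as a microstalk~\cite{nt,kkps2}.

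For general $\bM$ we do not construct the Poisson bracket, and we do not prove finite generation or normality. Our sufficient and necessary conditions for an orientation differ in general. Proposition~\ref{sharp} gives an exact criterion for homogeneous vector bundles with connected stabilizer.

\section{Setup and notation}

\subsection{Generalities}\label{gen}
Sheaves have coefficients in $\BC$, are taken in the classical topology, and may carry a $\BZ/2$-grading. Signs refer to the sum of this grading and the cohomological one. In $\CA_{\rm reg}$ the sheaf $\on{IC}_\lambda$ has parity $\dim\Gr^\lambda$, which makes $\CA_{\rm reg}$ commutative for the fusion constraint.

For a finite set $I$ and $x\in\BA^I(R)$ put $D=\prod_i(t-x_i)$. Let $\CO_x$ be the $D$-adic completion of $R[t]$, and $\CK_x=\CO_x[D^{-1}]$. We often drop the subscript. Each $a\in\CK_x$ is uniquely $a_++a_-$, where $a_+\in\CO_x$ and $a_-\in R[t,D^{-1}]$ vanishes at infinity. Let $\Res a\in R$ be the sum of the residues of $a\,dt$ along $D$. Then $\Res(a_+b_+)=\Res(a_-b_-)=0$.

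Let $\Gr_I\to\BA^I$ be the Beilinson--Drinfeld Grassmannian. Complexes on $\Gr_I$ and $\Gr$ are $G_\CO$-equivariant and twisted by the gerbe of square roots of $\CL_W$. The compact objects of $\Sat_W$ are the bounded constructible complexes with finite-dimensional support. Verdier duality $\BD$ preserves them, since the gerbe has order two.

For compact $F_1,\dots,F_k$ let $F_1\circledast\dots\circledast F_k$ be their convolution over $\BA^k$. We normalize it so that its $!$-fiber at $x$ is the external product, over the distinct points among the $x_i$, of the convolutions of the $F_i$ placed at that point. Let $\CC_I$ be the thick subcategory generated by the direct images of such complexes from the diagonals of $\BA^I$, including $\BA^I$ itself. Its objects are monodromic for dilations of $t$, because IC sheaves are.

\subsection{Vanishing cycles in families}\label{vc}
For a function $f$ put $\phi_fK=(R\Gamma_{\on{Re}f\ge0}K)|_{f=0}$. This functor is perverse $t$-exact. The inclusion
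$\{\on{Re}f\ge0\}\times\{\on{Re}f'\ge0\}\subset\{\on{Re}(f+f')\ge0\}$
induces the Thom--Sebastiani isomorphism~\cite{m}, which is visibly associative and symmetric.

Let $\pi\colon U\to B$ be a smooth morphism of schemes of finite type, $Z\subset U$ a closed subscheme with ideal $\CI$, and $\sigma$ a section of $\CI/\CI^2$. A \emph{chart} is a local representative $f\in\CI$ of $\sigma$, algebraic or holomorphic, whose vertical derivatives generate $\CI$. Here vertical means along the fibers of $\pi$. We call $(U,Z,\sigma)$ a \emph{critical datum} over $B$ if algebraic charts exist \'etale locally along $Z$.

For $z\in Z$ put $N_z=T_z(U/B)/T_z(Z/B)$. The vertical Hessian $h$ of a chart $f$ is a nondegenerate form on $N_z$. Any other representative has the form $f'=f+\frac12\sum c_{ij}\partial_if\partial_jf$, and $\partial f'\equiv(1+hc)\partial f$ modulo $\CI^2$. Hence $f'$ is a chart at $z$ if and only if its Hessian on $N_z$ is nondegenerate. The ratio of the discriminants of the two Hessians is $\det(1+hc)(z)$. These ratios are the transition functions $e_{f'}/e_f$ of a line bundle $\cD$ on $Z_{\rm red}$, with a trivialization $e_f$ for each chart.

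\begin{prop}\label{glue}
There is a functor $\phi_\sigma$ from $D^b_c(B)$ to constructible complexes on $Z$ twisted by the gerbe of square roots of $\cD$, which equals $\phi_f\pi^*$ in each chart $f$, the gerbe being trivialized by $e_f$. It is compatible with smooth base change in $B$, with direct image under closed embeddings into $B$, with pullback of the datum along smooth maps $U'\to U$, and with external products. The product isomorphisms are associative and symmetric. The functor extends to equivariant and twisted complexes.
\end{prop}

\begin{proof}
First let $F$ be perverse. Fix $z\in Z$, a chart $f$ at $z$, and a finite-dimensional space $\CQ$ of germs in $\CI^2$. Let $\CQ^\circ$ be the set of $Q\in\CQ$ for which $f+Q$ is a chart at $z$.

The germs of $\phi_{f+Q}\pi^*F$ form a local system on $\CQ^\circ$, by Moser's argument. Namely, the derivative of $f+Q$ in a direction of $\CQ$ lies in $\CI^2$. So it equals $\xi(f+Q)$ for a vertical vector field $\xi$ with coefficients in $\CI$. The resulting flow trivializes the family of functions, and fixes $Z$ and $\pi$.

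To compute the monodromy, use the Morse lemma with parameters to write $f=f_0+w_1^2+\dots+w_k^2$, where $k=\dim N_z$ and $f_0$ does not depend on the coordinates $w_i\in\CI$. Enlarge $\CQ$ so that it contains all $w_iw_j$. Then $\CQ^\circ$ is an affine bundle over the space of nondegenerate forms on $N_z$. Its fundamental group is trivial if $k=0$, and is otherwise generated by the loop that rescales $w_1^2$. By Thom--Sebastiani the monodromy along this loop is $-1$. So is the monodromy of $\sqrt{e_{f+Q}/e_f}$.

Parallel transport therefore identifies the twisted sheaves of any two charts, independently of the path. The cocycle condition follows, and shifted perverse sheaves glue. The stated compatibilities hold in charts. They hold in families of charts as well, so they commute with parallel transport.

Finally, $D^b_c(B)=D^b(\on{Perv}B)$ by~\cite{be}. Exact functors on perverse sheaves, in one or several variables, and isomorphisms between them, extend uniquely to the derived $\infty$-categories~\cite[\S7.4]{bckw}. The equivariant and twisted versions follow by smooth descent.
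\end{proof}

\begin{lem}\label{ambient}
Let $(U_i,Z_i,\sigma_i)$, $i=1,2$, be critical data over $B$, and $\kappa\colon Z_1\to Z_2$ a smooth $B$-morphism. Suppose that $\kappa$ extends locally to $B$-maps $U_1\to U_2$ pulling $\sigma_2$ back to $\sigma_1$. Then
\[\phi_{\sigma_1}F\simeq\kappa^*\phi_{\sigma_2}F\otimes\ell[k],\qquad k=\dim(U_2/B)+\dim\kappa-\dim(U_1/B),\]
for a twisted local system $\ell$ of rank one. The formation of $\ell[k]$ and of this isomorphism is compatible with the operations in Proposition~\ref{glue}.
\end{lem}

\begin{proof}
The datum $(\BA^1,0,0)$ over a point has the chart $w^2$ and vanishing cycles $\BC[-1]$. Multiplying one of our data by copies of it, we may assume $k=0$. All extensions of $\kappa$ have the same effect on $\sigma_2$, because the vertical derivatives of a chart lie in $\CI$. Near any point some holomorphic extension is smooth, and then the first datum is the pullback of the second. After trivializing the gerbes this gives a local isomorphism, defined up to sign.

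Two smooth extensions are joined by a connected family of such: interpolate linearly in fiber coordinates and omit finitely many complex values of the parameter. An isomorphism of perverse sheaves cannot vary in a connected family. So the local isomorphisms agree up to sign, and the signs define $\ell$. Products and base changes of smooth extensions are smooth extensions, which gives the compatibilities.
\end{proof}

For example, let $U_0\subset U$ be cut out near $z$ by elements of $\CI$ whose vertical differentials form a basis of $N_z^*$. These elements can replace the normal derivatives of a chart as generators of $\CI$. So $(U_0,Z,\sigma|_{U_0})$ is a critical datum near $z$, and Lemma~\ref{ambient} applies. We call it \emph{minimal}. On it every representative of $\sigma$ is a chart at $z$.

\subsection{Hyperbolic restriction}\label{hypres}
Let $\BC^\times$ act on an affine scheme $X$, with fixed locus $X^0$ and attracting locus $X^+$. For a monodromic constructible complex $K$, let $\hyp K$ be the $*$-restriction to $X^0$ of its $!$-restriction to $X^+$. This functor commutes with equivariant smooth pullback up to a shift, and it commutes with $\phi_f$ for an invariant function $f$~\cite{r}. We apply this on invariant affine neighborhoods of fixed points.

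We also use the contraction principle. On an open subset of $X^+$ containing $X^0$ and stable under $(0,1]\subset\BC^\times$, a complex that is locally constant along the orbits has the same cohomology as its restriction to $X^0$.

\subsection{Local models}\label{model}
Put $Y=\bM/\!\!/G$. Let $Y_\nil\subset Y$ be the zero fiber of the map $Y\to\mathfrak g^*/\!\!/G$ induced by $\mu$. For $y\in Y_\nil$ choose a point of the closed orbit over $y$, with stabilizer $H$ and moment value $\eta$. Losev's symplectic slice theorem~\cite[\S\S2.1--2.2, Proposition 2.26]{lo} provides the following.
\begin{itemize}
\item A cocharacter $\gamma$ of $G$ commuting with $H$, trivial if $\eta=0$.
\item A representation $E$ of $H\times\BC^\times$ with positive $\BC^\times$-weights.
\item A Hamiltonian structure on $\bM_y=G\times^HE$ for which $\omega$ and $\mu$ have weight $2$ under $z\bullet[g,e]=[g\gamma(z)^{-1},z\cdot e]$.
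\item An isomorphism of complex Hamiltonian $G$-manifolds between the parts of $\bM$ and $\bM_y$ lying over classical neighborhoods of $y\in Y$ and $0\in E/\!\!/H$.
\end{itemize}

\section{The ring object}

\subsection{The potential}\label{pot}
Choose a closed equivariant embedding $q\colon\bM\to A$ into a representation. The bundle $\bM\times A^*$ surjects onto $T^*\bM$. As $\bM$ is affine and $G$ is reductive, $\theta=\langle p,dq\rangle$ for an equivariant map $p\colon\bM\to A^*$. Thus $\bM$ is a closed symplectic subvariety of $V=A\oplus A^*$.

Let $B\subset\Gr_I$ be a large closed subvariety, stable under $G_\CO$ and under affine transformations of $t$. Choose $m$ so that $D^mg^{\pm1}$ has no poles on $V$ for $g\in B$, and take $n\gg m$. Let $J\bM\to\BA^I$ be the smooth scheme of maps $s\colon\on{Spec}(\CO_x/D^n)\to\bM$, and put $U=B\times_{\BA^I}J\bM$.

Locally on $U$ lift $g$ to $G_\CK$ and $s$ to $\bM_\CO$, and put $s'=g^{-1}s$. Let $\CR_I\subset U$ be the subscheme on which $s'$ has no poles. Its ideal $\CI$ is generated by the coordinates of $s'_-$. Increasing $n$ replaces $U$ and $\CR_I$ by iterated affine bundles over them. This does not affect the direct images below, nor does enlarging $B$, so we suppress $n$ and $B$.

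Work modulo $\CI^2$. Since $\bM$ is smooth, there is an arc $\tilde s\in\bM_\CO$ congruent to $s'$ modulo $\CI$. Then $s'-\tilde s$ is a section of $\tilde s^*T\bM$ over $\CK$ with coefficients in $\CI/\CI^2$. Set
\begin{equation}\label{sigma}
\sigma=\Res\theta(s'-\tilde s)\in\CI/\CI^2.
\end{equation}
This does not depend on $\tilde s$, since changing $\tilde s$ adds a term without poles. It does not depend on the lift of $g$, since $\theta$ is invariant. It is $G_\CO$-invariant, and additive under factorization.

Along $\CR_I$ we have two lattices $L=g^{-1}s^*T\bM$ and $L'=s'^*T\bM$ in $L'\otimes_\CO\CK$. Both are Lagrangian for $\Res\omega$. Put
\[\cD_\bM=\det(L'/D^nL)\otimes\det(L/D^nL)^{-1}.\]
The tangent bundle maps $G_\CO\backslash\CR_I$ to the Hecke stack of a symplectic group, and $\cD_\bM$ is the pullback of the determinant line bundle or of its inverse. The gerbe of square roots is the same in both cases.

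\begin{lem}\label{crit}
$(U,\CR_I,\sigma)$ is a critical datum over $B$. Its line bundle $\cD$ is $\cD_\bM$, compatibly with factorization.
\end{lem}

\begin{proof}
Write $s'=(q',p')$ and put $f=\Res\langle p'_+,q'_-\rangle$. As $\tilde s\equiv s'_+$ modulo $\CI$, the function $f$ represents $\sigma$. In particular $\sigma$ does not depend on the lift of $s$.

A vertical vector field varies $s'$ by some $a=(a^q,a^p)\in g^{-1}s^*T\bM$. We have $\Res\langle p',a^q\rangle=0$, because $\langle p',a^q\rangle=\langle gp',ga^q\rangle$ has no poles. Hence $\Res\langle p'_+,a^q_-\rangle=-\Res\langle p'_-,a^q_+\rangle$, and the derivative of $f$ is $\Res\omega(a_+,s'_-)$.

An arbitrary representative of $\sigma$ is $f_Q=f+\frac12\Res\omega(Qs'_-,s'_-)$. Here $Q\colon D^{-m}V_\CO/V_\CO\to V_\CO$ is an operator depending on the point of $U$, and the form $\Res\omega(Q\,\cdot,\cdot)$ is symmetric. Modulo $\CI^2$ the derivative of $f_Q$ is
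\begin{equation}\label{deriv}
\Res\omega(a_++Qa_-,\,s'_-).
\end{equation}

Along $\CR_I$ let $\pr\colon V_\CO\to L'$ be the symplectic projection, and define
\[\beta\colon L\to L',\qquad\beta(a)=\pr(a_++Qa_-).\]
It is the identity on $L\cap L'\supset D^nL$, so $\det\beta$ is a section of $\cD_\bM$. At a point $z$ we have $N_z=L/(L\cap L')$, and $\Res\omega$ identifies its dual with $L'/(L\cap L')$. By~\eqref{deriv} the Hessian of $f_Q$ is $(a,b)\mapsto\Res\omega(\beta a,b)$. So $\det\beta(z)$ is its discriminant. Since $a\mapsto a_-$ is injective on $N_z$, we can choose $Q$ with $\det\beta(z)\ne0$.

For this $Q$ we claim that $f_Q$ is a chart. The ideal $\CI$ is generated by the functions $\Res\omega(v,s'_-)$, $v\in V_\CO$. Modulo $\mathfrak m_z\CI$ such a function equals $\Res\omega(v,s'-\tilde s)$. This depends only on $\pr v$, because $s'-\tilde s$ is tangent to $\bM$. As $\beta$ is surjective at $z$, the functions~\eqref{deriv} span $\CI/\mathfrak m_z\CI$, and Nakayama's lemma proves the claim.

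The required isomorphism is $e_{f_Q}\mapsto\det\beta$. It is multiplicative under factorization, because discriminants are.
\end{proof}

\subsection{Locality}

\begin{lem}\label{local}
Let $(\bM',\theta')$ be a second variety as above. Let $\alpha$ be a $G$-equivariant biholomorphism, preserving $\omega$ and $\mu$, between the parts of $\bM$ and $\bM'$ over classical open subsets of their quotients. Then $\alpha$ identifies the corresponding parts of the two critical data.
\end{lem}

\begin{proof}
It suffices to test this on points with values in a local Artin algebra $R$. By factorization we may assume $\CO_x=R[\![t]\!]$. Let $y\in Y$ be the image of the center of $s$, and $\widehat\bM=\bM\times_Y\on{Spec}\widehat\CO_{Y,y}$. The loops $s$ and $s'$ have the same image in $Y$, so $s$, $s'$ and $\tilde s$ all factor through $\widehat\bM$.

Now $\BC[\widehat\bM]$ is the algebra of $G$-finite functions on the formal neighborhood of the fiber over $y$. This algebra is the same for holomorphic and for algebraic functions. Indeed, on each infinitesimal neighborhood the algebraic functions are dense and have finite-dimensional isotypic components. So $\alpha$ induces an equivariant isomorphism of schemes $\widehat\bM\simeq\widehat\bM'$, and hence matches the subschemes $\CR_I$.

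The form $\theta-\alpha^*\theta'$ is closed, invariant, and zero on the $G$-orbits. By the Poincar\'e lemma along a Luna slice, it equals $du$ near the fiber over $y$, for an invariant holomorphic function $u$. Its contribution to~\eqref{sigma} is $\Res(u(s')-u(\tilde s))$. This is zero, since $u(s')=u(s)$ has no poles.
\end{proof}

Taking $\alpha=\on{id}$, we see that $\sigma$ depends on $\theta$ only through $\omega$ and $\mu$.

\subsection{Orientations and the functional}\label{functional}
An \emph{orientation} of $(\bM,W)$ is a collection of $\BZ/2$-graded local systems $\fo_I$ of rank one on the stacks $G_\CO\backslash\CR_I$, twisted by the gerbe of square roots of $\cD_\bM\otimes\CL_W$, together with a unital factorization structure. That is, they are matched under permutations of $I$, restriction to diagonals, factorization, and adding a point at which $g$ is trivial, with the usual compatibilities and the Koszul sign rule. A factorization super square root, as in~\cite[\S4.1]{bdfrt}, gives an orientation.

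Fix an orientation. For a complex $\CG$ on $\Gr_I$, the complex $\varphi(\CG)=\phi_\sigma\CG\otimes\fo_I$ on $G_\CO\backslash\CR_I$ is untwisted. Evaluating $s$ at the points $x_i$ gives a map $\ev\colon G_\CO\backslash\CR_I\to Y^I\times\BA^I$. We put
\[\CP(\CG)=\ev_*\varphi(\CG),\qquad
\Psi_I(\CG)=\pr_*\big(\CP(\CG)|_{Y_\nil^I\times\BA^I}\big).\]
From now on $\pr$ denotes a projection to $\BA^I$. These complexes are bounded below and have constructible cohomology sheaves. By Proposition~\ref{glue} and the K\"unneth formula, $\Psi_I$ is compatible with direct images from diagonals, and with factorization.

Applied to one fiber of $\Gr_{\{1\}}$, this construction gives an exact functor $\Psi$ on the compact objects of $\Sat_W$. Translations identify the functors for different fibers. An ind-object is the same as an exact contravariant functor on compact objects. So we can define $\CA=\CA_{G,\bM}\in\Sat_W$ by
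\begin{equation}\label{rep}
\Psi(F)=\on{RHom}(\BD F,\CA)=R\Gamma_{G_\CO}(\Gr,F\otimes^!\CA).
\end{equation}

\begin{rem}\label{conical}
Suppose that $\theta$ has weight $2$ for a commuting $\BC^\times$-action and that $\BC[Y]$ is nonnegatively graded. This holds in cases (c)--(e) of Theorem~\ref{main}. Then $\Psi_I(\CG)=\pr_*\CP(\CG)$, so the restriction to $Y_\nil$ can be omitted. Indeed, $\BR_{>0}$ multiplies charts by positive constants, so $\CP(\CG)$ is locally constant along its orbits. Both $Y$ and $Y_\nil$ contract to $Y^{\BC^\times}$, and the contraction principle applies.
\end{rem}

\subsection{Base change}
Let $y\in Y_\nil$, and use the notation of~\S\ref{model}. Let $S$ be the fiber of $B$ over $0\in\BA^I$. If $\eta=0$, we also allow $S$ to be any closed union of $G_\CO$-orbits in this fiber. Write $i_S$ for the embedding of $S$, and for that of its preimage $\CR_S\subset\CR_I$.

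\begin{lem}\label{key}
Let $\CG$ be an equivariant complex on $B$, monodromic for dilations of $t$, with $i_S^!\CG=0$. Then the stalk of $\ev_*i_S^!\varphi(\CG)$ at $y$ is zero.
\end{lem}

\begin{proof}
By Lemma~\ref{local} we may replace $\bM$ by $\bM_y=G\times^HE$. The local system $\fo_I$ is then defined only over a neighborhood of $0\in E/\!\!/H$, which is enough. Consider the action $\nu$ of $z\in\BC^\times$ given by
\[x_i\mapsto z^{-2}x_i,\qquad g(t)\mapsto\gamma(z)g(z^2t),\qquad s(t)\mapsto\gamma(z)\big(z\bullet s(z^2t)\big).\]
It preserves $\CR_I$. It also preserves $\sigma$, because $\theta$ is multiplied by $z^2$ and the residue by $z^{-2}$. The complex $\CG$ is $\nu$-monodromic, and hence so is $\phi_\sigma\CG$.

\emph{Step 1: hyperbolic restriction on the base.}
The coordinates $x_i$ are repelling, so all attracting sets in $B$ lie over $0$. If $\eta=0$, they are the $G_\CO$-orbits. In either case $S$ contains the attracting set of every fixed component that it meets. Thus $\hyp\CG=0$ near each fixed point of $S$.

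\emph{Step 2: hyperbolic restriction of the vanishing cycles.}
Let $r\in\CR_S$ be a fixed point. Cut out a minimal datum $U_0$ at $r$ by $\nu$-homogeneous equations, and choose a $\nu$-invariant representative $f$ of $\sigma$ on it. Then $f$ is a chart. By Lemma~\ref{ambient} and~\S\ref{hypres}, near $r$ and up to shifts,
\[\hyp(\phi_\sigma\CG)\simeq\hyp(\phi_f\pi^*\CG)\simeq\phi_f\pi^*\hyp\CG=0.\]
The attracting set through $r$ lies in $\CR_S$. So $K=i_S^!\phi_\sigma\CG$ also satisfies $\hyp K=0$.

\emph{Step 3: contraction.}
Let $\CR'\subset\CR_S$ be the locus where $s$ takes values in the fiber $E\subset\bM_y$. Then $\CR_S=G_\CO\times^{H_\CO}\CR'$, where the groups are replaced by their jet quotients. The action map $G_\CO\times\CR'\to\CR_S$ is smooth. It is $\nu$-equivariant, with $\nu$ acting on $G_\CO$ by automorphisms, and it pulls $K$ back to $\BC\boxtimes K|_{\CR'}$. Therefore $\hyp(K|_{\CR'})=0$.

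If $(g,s)\in\CR'$, then $g^{-1}H$ is an arc in $G/H$, so $g\in\Gr_H$. On $\CR'$ the action $\nu$ rotates $g$ inside $\Gr_H$ and contracts $s$ to $0\in E$. So $\CR'$ is stratified by finitely many attracting sets, namely the preimages of the $H_\CO$-orbits.

The point $0\in E/\!\!/H$ has a basis of neighborhoods $\Omega$ stable under $(0,1]$. Apply the contraction principle to the part of a stratum lying over $\Omega$. The $!$-restriction of $K|_{\CR'}\otimes\fo_I$ to it has the same cohomology as the hyperbolic restriction, which is zero. Hence $K|_{\CR'}\otimes\fo_I$ has no cohomology over $\Omega$, and so no $H_\CO$-equivariant cohomology either. The latter is $R\Gamma(\Omega,\ev_*i_S^!\varphi(\CG))$.
\end{proof}

\begin{prop}\label{bc}
Let $\CG\in\CC_I$. Then $\Psi_I(\CG)$ is locally constant along the strata of the diagonal stratification of $\BA^I$. If $i$ is the embedding of a point or of a diagonal, the natural morphism
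\[\Psi_I(i_*i^!\CG)\longrightarrow i_*i^!\Psi_I(\CG)\]
is an isomorphism.
\end{prop}

\begin{proof}
We may assume that $\CG$ is one of the generators of $\CC_I$. Near a point $x\in\BA^I$, both $\CG$ and the critical datum are products over the clusters of equal coordinates of $x$.

We first show that $\CP(i_{x*}i_x^!\CG)\to i_{x*}i_x^!\CP(\CG)$ is an isomorphism over $Y^I_\nil$. By the K\"unneth formula and a translation, we may assume $x=0$. Let $j$ be the embedding of the complement of the fiber over $0$. The cone is $i_{0*}i_0^!\CP(j_*j^*\CG)$. It is supported on the diagonal $Y\subset Y^I$, and it vanishes along $Y_\nil$ by Lemma~\ref{key}.

Next let $T$ be a stratum. Translating the clusters independently trivializes all our data along $T$, locally on $\BA^I$. So the $!$-restriction of $\CP(\CG)$ to $Y^I\times T$ is, locally on $T$, a pullback from $Y^I$. The complex $\CP(\CG)$ is an iterated extension of the $*$-direct images of these restrictions. Such a direct image commutes with restriction to $Y_\nil^I$, because $T$ meets a small ball in a space of finite homotopy type. It follows that $\Psi_I(\CG)$ is locally constant along the strata, and that on $\CP(\CG)$ the functor $i_x^!$ commutes with restriction to $Y_\nil^I$. This proves the assertion for points.

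For a diagonal, apply the case of points to $\CG$ and to $i^!\CG$. The morphism is then an isomorphism on all costalks.
\end{proof}

\begin{rem}
Nilpotence is needed in Lemma~\ref{key}. Let $G=\BC^\times$, $\bM=T^*\BC^\times$ and $g=(t-x_1)/(t-x_2)$. The potential is $\pm(x_1-x_2)\mu$. The vanishing cycles of the constant sheaf are supported on $\mu=0$. If we first restrict to the diagonal, they have full support.
\end{rem}

\subsection{Multiplication}\label{mult}
Let $K$ be a complex on $\BA^I$, locally constant along the strata. Then $i_x^!K=R\Gamma_c(\Omega,K)$ for a small ball $\Omega$ around $x$. So for $x'\in\Omega$ there is a specialization map $i_{x'}^!K\to i_x^!K$. These maps are transitive, natural in $K$, and locally constant as $x'$ moves in its stratum. They are compatible with external products and with $!$-restriction to diagonals.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
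Off the diagonal, $\Psi_{\{1,2\}}(F_1\circledast F_2)$ is constant with costalk $\Psi(F_1)\otimes\Psi(F_2)$. By Proposition~\ref{bc}, its costalk on the diagonal is $\Psi(F_1\star F_2)$. Specialization gives a natural map
\begin{equation}\label{prod}
\Psi(F_1)\otimes\Psi(F_2)\longrightarrow\Psi(F_1\star F_2).
\end{equation}

\emph{Associativity.} Consider $\Psi_{\{1,2,3\}}(F_1\circledast F_2\circledast F_3)$. It is constant on the open stratum. Specialize from this stratum to the origin through the stratum $x_1=x_2\ne x_3$. By factorization and Proposition~\ref{bc}, this sends $a\otimes b\otimes c$ to $(ab)c$. Passing instead through $x_1\ne x_2=x_3$ gives $a(bc)$. The two agree by transitivity.

\emph{Unit.} Let $\delta$ be the unit of convolution. Then $\varphi(\delta)$ is the constant sheaf, so we have $1\in H^0\Psi(\delta)$. Over the support of $\delta\circledast F$, the critical datum is pulled back along the smooth map forgetting the jet at $x_1$. Pullback of sections gives a morphism $\Psi(F)\otimes\bomega_{\BA^2}\to\Psi_{\{1,2\}}(\delta\circledast F)$, where $\bomega$ is the dualizing complex. On costalks it is $a\mapsto1\otimes a$ off the diagonal and the identity on it. Hence $1\cdot a=a$, and likewise $a\cdot1=a$.

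\emph{The ring object.} Write $\CA$ as a filtered colimit of compact objects $F_\alpha$. By~\eqref{rep}, the spaces $\on{Ext}^j(F,\CA)$ are finite-dimensional for compact $F$. So the higher inverse limits vanish, and
\[\on{Hom}(\CA^{\star k},\CA)=\varprojlim\on{Hom}(F_\alpha^{\star k},\CA).\]
Since $\BD$ commutes with convolution, \eqref{prod} defines a morphism $\CA\star\CA\to\CA$. It is associative and unital by the above. By Lemma~\ref{local}, this ring object depends only on the stated data.

\emph{Commutativity.} The involution exchanging $x_1$ and $x_2$ preserves the critical datum and the orientation. It acts trivially over the diagonal. Off the diagonal it sends $a\otimes b$ to $\pm b\otimes a$, with the Koszul sign. For perverse $F_1,F_2$ it takes $F_1\circledast F_2$ to $F_2\circledast F_1$, and by definition it induces the fusion commutativity constraint. The complement of the diagonal is connected, so~\eqref{prod} is symmetric on perverse sheaves. This proves the assertion about $\CB$.

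If $W=0$, then $H^\bullet_{G_\CO}(\Gr,\CA)$ is the colimit of $H^\bullet\Psi(\bomega_X)$ over finite unions $X$ of Schubert varieties. Let $B$ be the support of $\bomega_X\circledast\bomega_X$. The trace map $\bomega_X\circledast\bomega_X\to\bomega_B$ is an isomorphism off the diagonal, so $\bomega_B\in\CC_{\{1,2\}}$. Products can therefore be computed by specialization in $\Psi_{\{1,2\}}(\bomega_B)$. The involution preserves $\bomega_B$, and the same argument applies.
\end{proof}

The following lemma compares~\eqref{prod} with products defined by convolution.

\begin{lem}\label{recog}
Let $\CB_I$, $|I|\le2$, be translation invariant ind-complexes on $\Gr_I$, compatible with $!$-restriction to the diagonal, and let $\CB$ be their $!$-fiber on $\Gr$. Let $\mathsf m\colon\CB\circledast\CB\to\CB_{\{1,2\}}$ be a morphism that is invertible off the diagonal. Suppose that $\Psi_I(\CG)\simeq\pr_*(\CG\otimes^!\CB_I)$, with equivariant direct image, compatibly with the diagonal and, via $\mathsf m$, with factorization. Then $\CA\simeq\CB$, and the product is the restriction of $\mathsf m$ to the diagonal.
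\end{lem}

\begin{proof}
The isomorphism of objects follows from~\eqref{rep}. For $a_i\colon\BD F_i\to\CB$, the composite $\mathsf m\circ(a_1\circledast a_2)$ defines a morphism $\bomega_{\BA^2}\to\Psi_{\{1,2\}}(F_1\circledast F_2)$. Its costalk is $a_1\otimes a_2$ off the diagonal and $\mathsf m\circ(a_1\star a_2)$ on it. The specialization maps of $\bomega_{\BA^2}$ are identities.
\end{proof}

\section{Coulomb branches of Hamiltonian varieties}

\subsection{Anomaly cancellation}
We recall a construction from~\cite[\S\S3,7]{gl}. A morphism $BG\to B^4\mu_2$ defines a factorization $\mu_2$-gerbe on the Hecke stack. Namely, two maps from the disc to $BG$, identified on the punctured disc, give a $4$-cocycle supported on the divisor, and one integrates it over the disc. This is additive in the morphism. It uses nothing else about $BG$, so it applies functorially to any algebraic stack in its place.

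For a simply connected group, factorization gerbes are classified by their quadratic forms on coweights. The gerbe of square roots of the determinant line bundle of a symplectic representation has the form $(-1)^{\on{Tr}(\lambda,\lambda)/2}$, and it corresponds to $c_2\bmod2$.

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Before truncation of the arcs, $G_\CO\backslash\CR_I$ classifies pairs of maps from the disc to $\bM/G$ identified on the punctured disc. Consider the symplectic bundle $T\bM\oplus W\oplus\CE\oplus\CE^*$ on $\bM/G$. Its second Chern class is $c_2(T\bM)+c_2(W)-c_1(\CE)^2$, which is even. A nullhomotopy of the resulting map $\bM/G\to B^4\mu_2$ trivializes the unital factorization gerbe of square roots of
\[\cD_\bM\otimes\CL_W\otimes\CL_{\CE\oplus\CE^*}.\]
The last factor is pulled back from the Hecke stack of $\BC^\times$, where it has a factorization super square root~\cite[\S4.2]{bdfrt}. Together these give an orientation.
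\end{proof}

\begin{prop}\label{sharp}
If $(\bM,W)$ has an orientation, then for every $x\in\bM$ with closed orbit and stabilizer $H$, the map $\pi_4H\to\pi_4\Sp(T_x\bM\oplus W)$ is zero. Conversely, suppose that $\bM\simeq G\times^HE$ as a $G$-variety, where $H$ is connected reductive and $E$ is a representation. Then this condition at $x=[1,0]$ implies that an orientation exists.
\end{prop}

\begin{proof}
By~\cite[Proposition 4.1.2]{bdfrt}, the condition means that $\on{Tr}(\lambda,\lambda)/2$ is even on the coroot lattice of $H$, the trace being taken in $T_x\bM\oplus W$.

Let $H^{\rm sc}$ be the simply connected cover of the derived group of $H^\circ$. Pull an orientation back to its Grassmannian along $h\mapsto(h,x)$. This Grassmannian is connected, so the pullback is even. It therefore trivializes the induced factorization $\BC^\times$-gerbe, whose quadratic form must be trivial.

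Conversely, scaling $E$ deforms the symplectic bundle $T\bM$ on $\bM/G=E/H$ to the pullback of $T_x\bM$ from $BH$. Gerbes with finite band are homotopy invariant. So the super square root of~\cite[\S4.1]{bdfrt} for the $H$-module $T_x\bM\oplus W$ pulls back to an orientation.
\end{proof}

\subsection{Linear type}
Let $\bM$ be a symplectic representation, with $\theta=\frac12\omega(v,dv)$, and let $W=\bM$. The gerbes of square roots of $\cD_\bM$ and $\CL_W$ coincide, so the constant sheaf is an orientation.

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Let $\Lambda$ be a finite-dimensional symplectic space with a Lagrangian $\Lambda_0$. Over its Lagrangian Grassmannian consider
\[U=\LGr\times\Lambda_0,\qquad Z=\{(\Lambda_1,s):s\in\Lambda_1\},\qquad\sigma=\tfrac12\omega(\tilde s,s),\]
where $\tilde s\in\Lambda_1$ is congruent to $s$ modulo $\CI$. A Lagrangian complement to $\Lambda_0$ identifies an open subset of $\LGr$ with the space of quadratic forms on $\Lambda_0$. Over it the universal form $f$, with the appropriate sign, is a chart. These open subsets cover $\LGr$.

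Take $\Lambda=D^{-m}\bM_\CO/D^m\bM_\CO$, with $\Lambda_0$ the image of $\bM_\CO$. By~\eqref{sigma}, the datum of~\S\ref{pot} is, up to an affine bundle, the pullback of this one along $\iota\colon g\mapsto g\bM_\CO$.

In a chart, homogeneity in $s$ gives $\pi_*\phi_\sigma\CG=\pi_*R\Gamma_{\on{Re}f\ge0}\pi^*\CG$. This commutes with $!$-pullback in the base. Apply it to the graph of $\iota$ and the complex $\CG\boxtimes\bomega_\LGr$. The base change morphism, which is globally defined by adjunction, is then an isomorphism
\[\pi_*\phi_\sigma\CG\simeq\CG\otimes^!\iota^!\Theta,\qquad\Theta:=\pi_*\phi_\sigma\bomega_\LGr.\]
By Remark~\ref{conical}, $\Psi_I(\CG)=\pr_*(\CG\otimes^!\iota^!\Theta)$.

Let $\Theta'$ correspond under Riemann--Hilbert to the family of $\on{RHom}$'s between the modules over the Weyl algebra of $\Lambda$ attached to $\Lambda_0$ and $\Lambda_1$. By Kashiwara's lemma, the ring object of~\cite{bdfrt} is $\iota^!\Theta'$. Composition of morphisms, for the three lattices of the convolution diagram over $\BA^2$, gives a morphism $\mathsf m$ as in Lemma~\ref{recog}. It restricts to their product on the diagonal and to the K\"unneth isomorphism off it. So it remains to identify $\Theta$ with $\Theta'$, compatibly with direct sums of symplectic spaces.

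In a chart, both are Fourier transforms of the direct image of the constant sheaf under the squaring map $\Lambda_0\to\on{Sym}^2\Lambda_0$. Up to the same shift, this is the sum of two IC sheaves of rank one, on the open orbit and on the orbit of codimension one of the stabilizer of $\Lambda_0$; see~\cite[Proposition 5]{ly} and~\cite[\S\S3.1, 5.3]{bdfrt}. These orbits are an affine space and an affine bundle over $\BP(\Lambda_0)$, so they are simply connected. Hence $\Theta\simeq\Theta'$, uniquely up to a scalar on each summand. Call the summands even and odd, the even one having nonzero costalk at $\Lambda_0$.

Fix an isomorphism for $\dim\Lambda=2$ that respects $1$ in this costalk. Normalize it for all $\Lambda$ by $!$-restriction to the line of Lagrangians containing a hyperplane of $\Lambda_0$. For a direct sum of two spaces, the Thom--Sebastiani and K\"unneth isomorphisms differ by an automorphism of $\Theta\boxtimes\Theta$. This consists of four scalars $c_{ab}$, $a,b\in\BZ/2$. Restriction to the base point of either factor gives $c_{0b}=c_{a0}=1$. Restriction to a product of two lines shows that $c_{11}$ does not depend on the spaces. Rescaling our isomorphism on the odd summand makes $c_{11}=1$. Now apply Lemma~\ref{recog}.
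\end{proof}

If $\bM$ satisfies the anomaly cancellation condition, a super square root of $\CL_\bM$ is an orientation of $(\bM,0)$. It untwists both objects in the same way, so we also recover the Coulomb branch of~\cite[\S4.1]{bdfrt}.

\subsection{Cotangent type}

\begin{proof}[Proof of Theorem~\ref{main}(d)]
Embed $\bN$ equivariantly as a closed subvariety of a representation $A$. Let $X=B\times_{\BA^I}J\bN$, with jets taken modulo $D^{n+m}$. Let $\iota\colon\CR_\bN\to X$ be the variety of triples of~\cite{bfn1}, that is, the locus of $(g,q)$ for which $q'=g^{-1}q$ has no poles. Let $U_1\to X$ be the vector bundle with fiber $A^*\otimes\CO/D^{n+m}$ associated with the torsor of lifts of $g$. For $\tilde p$ in this fiber put
\[f_1=\Res\langle\tilde p,q'\rangle.\]
Let $Z_1$ be the vertical critical locus of $f_1$ over $B$. Since $f_1$ is linear in $\tilde p$, it lies in the ideal $\CI_1$ of $Z_1$. So we get a critical datum with a global chart, which is equivariant and additive under factorization.

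The equations of $Z_1$ say that neither $q'$ nor the covector $p=(g\tilde p)|_{T_q\bN}$ has poles. Thus $(g,q,\tilde p)\mapsto(g,(q,p))$ is a map $\kappa\colon Z_1\to\CR_I$. It is an iterated affine bundle: one extends the jet of $q$, and then lifts $g^{-1}p$ to $A^*$.

Modulo $\CI_1^2$, choose an arc $\tilde q$ in $\bN$ congruent to $q'$. Under an extension of $\kappa$, the class~\eqref{sigma} pulls back to $\Res\langle\tilde p,q'-\tilde q\rangle=f_1$. So Lemma~\ref{ambient} gives
\[\phi_{f_1}\pi^*\CG\simeq\kappa^*\phi_\sigma\CG\otimes\ell[k].\]
Counting dimensions shows that $-k$ is the index of the lattice $g\,q'^*T\bN$ in $q^*T\bN$. For linear $\bN$ this is the integer used for regrading in~\cite[\S4.2]{bdfrt}.

The local system $\ell$ descends along $\kappa$, and $\ell[k]$ has a unital factorization structure by Lemma~\ref{ambient}. Hence $\ell$, with parity $k$, is an orientation. With this orientation $\kappa^*\varphi(\CG)$ is $\phi_{f_1}\pi^*\CG$, with degree and parity both shifted by $k$.

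The set $\{\on{Re}f_1<0\}$ is empty over $\CR_\bN$ and is a bundle of half-spaces over its complement. By homogeneity in $\tilde p$, the direct image of $\phi_{f_1}\pi^*\CG$ to $X$ is therefore $\iota_*\iota^!$ of the pullback of $\CG$. So, up to regrading, $\Psi_I(\CG)=\pr_*(\CG\otimes^!\CB_I)$, where $\CB_I$ is the renormalized direct image of the dualizing complex of $\CR_\bN$.

The product of~\cite{bfn1} is Gysin restriction along the diagonal of the arc space, followed by proper direct image. Both operations make sense over $\BA^2$, cf.~\cite[\S3]{bfn2}. Off the diagonal the intersection is transverse, and they give the factorization isomorphism. Apply Lemma~\ref{recog}.
\end{proof}

\section{Odds and ends}

\subsection{The monopole formula}
Let $W=0$, and suppose that $\theta$ has weight $2$ for a commuting $\BC^\times$-action under which $\BC[\bM]$ is nonnegatively graded. Let $\lambda$ be a dominant coweight, $G^\lambda$ its centralizer, and $i_\lambda$ the embedding of $\Gr^\lambda$. For a component $C$ of the fixed locus $\bM^\lambda$, let $d_\lambda(C)$ be the sum of the positive weights of $\lambda$ on $T\bM|_C$. The following extends~\cite[Lemma 3.3.1]{bdfrt}.

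\begin{prop}
There are local systems $\fo_C$ of rank one such that
\[H^\bullet_{G_\CO}(\Gr^\lambda,i_\lambda^!\CA_{G,\bM})\simeq\bigoplus_CH^\bullet_{G^\lambda}(C,\fo_C)\,[2\dim\Gr^\lambda-d_\lambda(C)].\]
These spaces form the first page of a spectral sequence converging to $H^\bullet_{G_\CO}(\Gr,\CA_{G,\bM})$.
\end{prop}

\begin{proof}
The left side is $H^\bullet\Psi(F)$ for $F=i_{\lambda*}\bomega_{\Gr^\lambda}$. The closed orbits over $Y^{\BC^\times}$ lie in $\bM^{\BC^\times}$, where $\mu=0$. So Lemma~\ref{key} applies at these points, with $S$ the boundary of $\Gr^\lambda$. By the contraction in Remark~\ref{conical}, $\Psi(F)$ is the equivariant cohomology of $\varphi(F)$ over $\Gr^\lambda$.

The fiber over $t^\lambda$ is $\bM_\CO\cap t^\lambda\bM_\CO$. It contracts to $\bM^\lambda$ by $s\mapsto\lim_{z\to\infty}\lambda(z)s(0)$. Over $C$ it is smooth of codimension $d_\lambda(C)$ in the space of jets, since Luna's slice theorem for $\lambda(\BC^\times)$ reduces this to the linear case. Thus over $\Gr^\lambda$ each chart is a Morse--Bott function. So $\varphi(F)$ is there a local system of rank one in degree $d_\lambda(C)-2\dim\Gr^\lambda$. The spectral sequence is that of the filtration by support.
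\end{proof}

\subsection{The Whittaker cotangent bundle}
The variety $\bM=G\times\Sigma$ is the model of~\S\ref{model} with $H$ trivial, $\eta$ regular nilpotent, and $\gamma=2\rho^\vee$.

\begin{proof}[Proof of Theorem~\ref{main}(e)]
Dividing by the action of $G_\CO$ on the arcs in $G$ turns $U$ into $B\times J\Sigma$, and the critical locus into $\{1\}\times J\Sigma$. The latter is contractible, so the orientation plays no role. For $g$ near $1$, in $\ker(G[t^{-1}]\to G)$, formula~\eqref{sigma} is represented by
\[f(g,\xi)=-\Res\langle\xi,\log g\rangle,\]
where $\xi$ is a polynomial of degree less than $n$ and $\log g$ is expanded in $t^{-1}$. Here $N_z=0$, so $f$ is a chart. It is $\nu$-invariant.

The action $\nu$ contracts $\{1\}\times J\Sigma$ to $r=(1,\eta)$. So $\Psi(F)$ is the stalk at $r$ of $\phi_f(F\boxtimes\BC)$, or equally of its hyperbolic restriction.

Let $U_G$ be the maximal unipotent subgroup on which $\gamma$ has positive weights, and $I_u\subset G_\CO$ its preimage. Near $r$ the fixed locus of $\nu$ is the group $t^{-\rho^\vee}U_Gt^{\rho^\vee}$, and $f$ restricts to a nondegenerate character $\psi$ of it. The attracting set of this group in $\Gr$ is the orbit $X$ of the base point under $t^{-\rho^\vee}I_ut^{\rho^\vee}$. By~\S\ref{hypres},
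\[\Psi(F)=(\phi_\psi\hyp F)_1=R\Gamma\big(X,R\Gamma_{\on{Re}\psi\ge0}\,i_X^!F\big).\]
The second equality holds because $\gamma$ contracts the fixed group to $1$ and rescales $\psi$.

As $\psi$ is homogeneous, the right side is the de Rham cohomology of $i_X^!F$ twisted by the exponential of $\psi$. Up to a shift, this is the costalk along $X$ of the Iwahori--Whittaker average of $F$. By the geometric Casselman--Shalika formula~\cite[\S2.2]{abbgm}, the average of $\on{IC}_\lambda$ is the clean extension from the orbit labelled by $\lambda$, and $X$ is labelled by $0$. Hence $\Psi(\on{IC}_\lambda)=0$ for $\lambda\ne0$. Since $\Psi(\delta)=\BC$, we get $\BC[\bM^\vee]=\BC$.
\end{proof}

\end{document}
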